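# An Isogeny Theorem for Shimura Varieties of Arbitrary Type

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** We prove that a Hodge generic point of an adjoint Shimura variety over a number field is determined up to isogeny by its étale and de Rham realizations, together with the $p$-adic comparison isomorphisms between them. This includes the types $E_6$, $E_7$, and mixed $D_n$, which are not related to abelian varieties. The proof uses the good reduction of the Shimura variety at almost all primes.

## 1. Introduction

Let $\overline{\mathbb Q}$ be the algebraic closure of $\mathbb Q$ in $\mathbb C$. Shimura varieties are expected to be moduli spaces of motives, and so the realizations of a point should determine its isogeny class. For Siegel modular varieties this is a theorem of Faltings. Outside the abelian type no such family of motives is known. We show that integral canonical models can take its place in the proof of an isogeny theorem. We first recall the realizations, then state the results, compare them with earlier work, and describe the proof.

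**1.1. Realizations.** Let $(G,\mathcal X)$ be a Shimura pair with $G$ adjoint and non-trivial, and let $\mathfrak g=\mathrm{Lie}(G)$. Let $K\subset G(\mathbb A_f)$ be a neat compact open subgroup, and let $S$ be the canonical model of level $K$. The Shimura variety of infinite level is a $K$-torsor $S_\infty\to S$.

The adjoint representation defines on $S$ a variation of Hodge structures, $p$-adic local systems $\mathbb V_p$, and a filtered vector bundle with connection $\mathcal V$ (see [Mi]). All of these carry Lie brackets. The local system $\mathbb V_p$ is de Rham in the sense of [Sc], and it is associated to $\mathcal V$. This association is compatible with tensor operations, Hecke correspondences, and maps of Shimura pairs ([LZ], [DLLZ, Thm. 1.2]).

Let $F\subset\overline{\mathbb Q}$ be a number field containing the reflex field, and let $x\in S(F)$. We get Lie algebras $\mathfrak g_{x,B}$, $\mathfrak g_{x,p}$, and $\mathfrak g_{x,dR}$ over $\mathbb Q$, $\mathbb Q_p$, and $F$. Each embedding $\iota:\overline{\mathbb Q}\to\overline{\mathbb Q}_p$ gives an isomorphism
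$$\mathfrak g_{x,dR}\otimes_{F,\iota}B_{dR}\simeq\mathfrak g_{x,p}\otimes_{\mathbb Q_p}B_{dR}.\tag{1}$$
A $K$-stable lattice in $\mathfrak g\otimes\mathbb A_f$ defines lattices $\Lambda_{x,p}\subset\mathfrak g_{x,p}$. For almost all $p$ they do not depend on the choice.

Write $x=[h,g]$ with $h\in\mathcal X$. The point $x$ is *Hodge generic* if the Mumford–Tate group of $h$ is $G$. Two points are *isogenous* if they lie in one Hecke orbit, that is, if their elements $h$ are $G(\mathbb Q)$-conjugate.

**1.2. Definitions.** Let $(G',\mathcal X',K',S',x')$ be a second set of such data over $F$. Let
$$z:\mathfrak g_{x,dR}\to\mathfrak g'_{x',dR}$$
be an isomorphism of Lie algebras over $F$. By (1) it induces $z_\iota:\mathfrak g_{x,p}\otimes B_{dR}\to\mathfrak g'_{x',p}\otimes B_{dR}$.

**(a)** We say $z$ is *integral at $p$* if $z_\iota(\Lambda_{x,p})=\Lambda'_{x',p}$ for every $\iota$. Then $z_\iota$ is an isomorphism of representations of the decomposition group of $\iota$, and $z$ respects the filtrations.

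**(b)** We say $z$ is *Tate at $p$* if moreover the map $z_\iota:\Lambda_{x,p}\to\Lambda'_{x',p}$ does not depend on $\iota$. We then denote it by $z_p$. It commutes with $\mathrm{Gal}(\overline{\mathbb Q}/F)$.

**(c)** We say $z$ is *Hodge* if $z_{\mathbb C}$ comes from an isomorphism of rational Hodge structures $\mathfrak g_{x,B}\to\mathfrak g'_{x',B}$.

**1.3. Main Theorem A.** *Assume that $x$ is Hodge generic. Then $z$ is Hodge if and only if it is Tate at almost all primes.*

**1.4. Corollary.** *Let $x,x'\in S(F)$ with $x$ Hodge generic. Then $x$ and $x'$ are isogenous if and only if, after enlarging $F$, there is an isomorphism $z$ which is Tate at almost all primes and for which $z_{\mathbb C}$ is an inner automorphism of $\mathfrak g_{\mathbb C}$.*

The global condition 1.2 (b) is needed only on a smaller set of primes.

**1.5. Main Theorem B.** *Assume that $x$ is Hodge generic, that $G$ splits over $F$, and that:*

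**(i)** *$z$ is integral at almost all primes;*

**(ii)** *the primes which split completely in $F$ and at which $z$ is Tate have positive upper Dirichlet density.*

*Then $z$ is Hodge.*

Every non-special algebraic point of any Shimura variety gives a Hodge generic point for the adjoint group of its Mumford–Tate group. In this form the theorems apply to all such points.

These results fall short of the full analogue of Faltings' theorem, which would assume only an isomorphism of Galois representations. We also assume that its de Rham counterpart is defined over a number field, and the proof needs this.

**1.6. Earlier results related to Theorems 1.3 and 1.5.**

**(i)** Integral canonical models of abelian type are the subject of [Va], [Ki], and [KM]. For arbitrary type and almost all primes they are due to Bakker, Shankar, and Tsimerman [BST]. Madapusi and Youcis [MY] proved a Serre–Tate property for them, using the apertures of Drinfeld and of Gardner and Madapusi [GM]. This is our main input.

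**(ii)** Faltings [Fa] proved the isogeny theorem for abelian varieties, and Xie and Yang [XY] gave a new proof. See [Com] for adjoint realizations of abelian type. All these arguments use abelian varieties. For arbitrary type, [BST] contains an isogeny theorem for ordinary points over finite fields. We know of no earlier one over number fields.

**(iii)** Ogus [Og] asked when de Rham classes fixed by almost all crystalline Frobenius maps are Hodge. For homomorphisms of abelian varieties this follows from the algebraization method of the Chudnovskys, André, and Bost; see [Bo] and [Ta]. That method uses the uniformization by $\mathbb C^g$, whereas $S$ is uniformized by a bounded domain.

**(iv)** Our plan of algebraizing a formal graph by the product formula comes from [Bo] and [BC]. We carry it out with Laurent's interpolation determinants [La]. Sums of the form $\sum_{q\mid n}\log q/q$, which drive our proof, occur in the height of the Hecke correspondences on the modular curve ([Coh], [Au]).

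**1.7. On the strategy of the proofs.** The map $z$ defines an isomorphism $\psi$ between the formal neighborhoods of $x$ and $x'$. By Serre–Tate theory, $\psi$ is integral at almost all primes. This does not make it algebraic, because its radius of convergence at the other places may be small.

We therefore consider all translates of the graph of $\psi$ by a Hecke correspondence of level $n$ at once. Four facts are used.

- The loss at the bad and archimedean places is bounded independently of $n$.
- At a prime $q\mid n$, a proportion of order $1/q$ of the branches of the correspondence factor through $q$-th powers in one Serre–Tate coordinate. This gives a gain of order $\log q/q$.
- By the maximum principle, the same gain holds when $x$ is not ordinary at $q$.
- If the graph contains no algebraic curve, one can interpolate along all its translates by polynomials of negligible degree.

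Since $\sum\log q/q$ diverges, the graph contains an algebraic curve. The monodromy of this curve gives the isomorphism of Hodge structures.

## 2. Preliminaries

Subsections 2.1 to 2.3 treat the local structure of Shimura varieties. Subsections 2.4 and 2.5 prove two general lemmas. Let $d=\dim S$. We normalize $|p|=1/p$ at places above $p$.

**2.1. Period maps.** The connection trivializes $\mathcal V$ on the formal completion $\widehat S_x$. Thus $\mathrm{Fil}^0\mathcal V$ defines a map $\mathrm{per}_x$ from $\widehat S_x$ to the variety of parabolic subalgebras of $\mathfrak g_{x,dR}$. As $\mathcal X$ is open in its compact dual, $\mathrm{per}_x$ is an isomorphism onto the completion of this variety at $\mathrm{Fil}^0$. At every place, $\mathrm{per}_x$ and its inverse have a positive radius of convergence.

**2.1.1. Lemma.** *Let $\mathbb D$ be a polydisc over a complete discretely valued field of mixed characteristic $(0,p)$ with perfect residue field. Let $f:\mathbb D\to S^{an}$ and $f':\mathbb D\to S'^{an}$ be morphisms, and let $\theta:f^*\mathbb V_p\to f'^*\mathbb V'_p$ be an isomorphism of local systems of Lie algebras. Then on the formal neighborhood of $0$ we have*
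$$\mathrm{per}_{f'(0)}\circ f'=D_{dR}(\theta_0)\circ\mathrm{per}_{f(0)}\circ f.$$

*Proof:* Association is preserved by pull-back. So $D_{dR}(\theta)$ is a horizontal filtered isomorphism $f^*\mathcal V\to f'^*\mathcal V'$, with value $D_{dR}(\theta_0)$ at $0$. $\square$

**2.2. Integral canonical models.** Spread out $S$ to a smooth quasi-projective scheme $\mathcal S$ over $O_F[1/N]$, and $G$ to an adjoint group scheme $\mathcal G$ over $\mathbb Z[1/N]$. We take $N$ even and sufficiently divisible. For $p\nmid N$, the field $F$ is then unramified at $p$ and $K=K_pK^p$ with $K_p=\mathcal G(\mathbb Z_p)$. Let $\mathbb L_p$ be the resulting $K_p$-torsor on $S$.

An *aperture* is a $\mathcal G$-torsor of a given minuscule type on the syntomification of a $p$-adic formal scheme [GM]. It has an étale realization, which is a crystalline $K_p$-torsor on the generic fibre. For $N$ sufficiently divisible, $\mathcal S$ is at each place above $p\nmid N$ the base change of a limpid integral canonical model in the sense of [MY]. We use the following results, all stated in the introduction of [MY].

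**(a)** The $p$-adic completion of $\mathcal S$ carries an aperture with étale realization $\mathbb L_p$. Its classifying map to the stack of apertures is formally étale.

**(b)** A point of $S$ over a complete discretely valued field with perfect residue field extends to $\mathcal S$ if the pull-back of $\mathbb L_p$ is crystalline.

**(c)** For every prime $q\nmid pN$, the torsor $\mathbb L_q$ extends over the localization of $\mathcal S$ at $p$. (This rests on [KP].)

**(d)** The $\mu$-ordinary locus is dense in the special fibre.

**(e)** Over a normal flat base, the étale realization of apertures is fully faithful.

Let $\kappa$ be an algebraically closed field of characteristic $p$, with $W=W(\kappa)$ an $O_F[1/N]$-algebra, and let $A=W[[u_1,\dots,u_d]]$. Every line bundle on $\mathrm{Spec}\,A[1/p]$ is trivial. Restriction of finite étale covers from $\mathrm{Spec}\,A[1/p]$ to the open unit polydisc is fully faithful, because by [dJ, Thm. 7.4.1] a cover acquires no new idempotents. Thus an isomorphism on the polydisc between two algebraic $K_p$-torsors is algebraic.

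**2.2.1. Lemma.** *Let $\mathcal Q$ be an aperture on $\mathrm{Spf}\,A$, with étale realization $\mathbb L$ on the open polydisc. Let $y\in S(W[1/p])$, and let $\theta_0:y^*\mathbb L_p\simeq\mathbb L|_0$. Then there are a morphism $j:\mathrm{Spec}\,A\to\mathcal S$ with $j(0)=y$ and an isomorphism $j^*\mathbb L_p\simeq\mathbb L$ extending $\theta_0$.*

*Proof:* By (b), $y\in\mathcal S(W)$. The aperture at $y$ has the same type as $\mathcal Q|_0$, since the type is determined by the Hodge–Tate cocharacter. By (e), $\theta_0$ comes from an isomorphism between these two apertures. By (a), the point $y$ and this isomorphism lift compatibly to all the rings $A/(p^a,(u)^b)$. $\square$

For a $\mathbb Z_p$-lattice $\Lambda$, let $\mathbb T_\Lambda=\widehat{\mathbb G}_m\otimes\Lambda$ over $W$. Extracting $p$-power roots of the coordinates and of $1$ defines the *Kummer torsor* on its generic fibre. Its group is $\Lambda\rtimes\mathbb Z_p^\times$, and it is functorial in $\Lambda$. The next statement is the split case of ordinary Serre–Tate theory (cf. [MY]).

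**2.3. Proposition.** *Assume that $\mathcal G_{\mathbb Z_p}$ is split. Let $A$ be the completed local ring of $\mathcal S_W$ at a $\mu$-ordinary $\kappa$-point. Then there is a minuscule cocharacter $\mu$ of $\mathcal G_{\mathbb Z_p}$ with the following property. Let $U$ be the commutative unipotent subgroup on which $\mu$ has weight $1$, and let $\mathfrak u=U(\mathbb Z_p)$. There is an isomorphism $\mathrm{Spf}\,A\simeq\mathbb T_{\mathfrak u}$ under which $\mathbb L_p$ is the push-out of the Kummer torsor along*
$$\mathfrak u\rtimes\mathbb Z_p^\times\to K_p,\qquad(u,a)\mapsto u\,\mu(a).$$

*Proof:* As $\mathcal G_{\mathbb Z_p}$ is split, the $\mu$-ordinary aperture over $\kappa$ is induced from the Breuil–Kisin twist by a cocharacter defined over $\mathbb Z_p$ (see [Wo, Sect. 7] and [MY]). We choose the sign of $\mu$ so that its split lift to $W$ has étale realization $\mu\circ\chi$, where $\chi$ is the cyclotomic character.

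This aperture has a natural reduction to $U\rtimes\mathbb G_m$. By the Dieudonné equivalence of [GM], deformations of the reduction are extensions of $\mathbb Q_p/\mathbb Z_p$ by $\mathfrak u\otimes\mu_{p^\infty}$. They are classified by $\mathbb T_{\mathfrak u}$, and the étale realization is the Kummer torsor.

Pushing out to $\mathcal G$ and using 2.2 (a), we get a map $\mathbb T_{\mathfrak u}\to\mathrm{Spf}\,A$. The Grothendieck–Messing theory of [GM] is functorial in the group, and it identifies both tangent spaces with $\mathrm{Lie}(U)\otimes\kappa$. Hence this map of formally smooth schemes is an isomorphism. $\square$

**2.4. Lemma.** *Let $Y$ be an étale torsor on the closed unit polydisc over $\mathbb C_p$, under a finite group of order not divisible by $p^{a+1}$. Then $Y$ is trivial on every closed polydisc about $0$ of radius less than $p^{-2a-1}$.*

*Proof:* We use the method of Dwork's transfer principle. Let $\mathcal H$ be the completed residue field of the Gauss point, and let $L$ be that of a point of $Y$ above it. Let $\partial$ be a partial derivative. We have $|\partial f|\le|f|$ on $\mathcal H$, and hence on its unramified extensions. The value group of $\mathcal H$ is divisible. So $L$ is reached from an unramified extension by at most $a$ cyclic steps of degree $p$.

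Let $L_1\subset L_2$ be such a step, with $|\partial f|\le c|f|$ on $L_1$. An element $f\in L_2$ is a sum of Galois eigenvectors $f_i$ with $|f_i|\le p|f|$ and $f_i^p\in L_1$. For $f_i\ne0$ we have $\partial f_i/f_i=\partial(f_i^p)/(pf_i^p)$. Therefore $|\partial f|\le p^2c|f|$.

The supremum norm on $Y$ is attained above the Gauss point. Thus $\partial$ has norm at most $p^{2a}$ on $O(Y)$. Since $|I!|\ge p^{-|I|}$, the Taylor expansion at any point above $0$ converges on the stated polydisc. It defines a section through that point. $\square$

**2.5. Lemma.** *Let $y_1,\dots,y_s$ be distinct points of $\mathbb A^M_{\overline{\mathbb Q}}$, and let $V_i$ be a smooth formal germ of subvariety at $y_i$. Assume that no $V_i$ contains a branch of an algebraic curve. Let $\mathcal O=\prod_iO(V_i)$, with Jacobson radical $\mathfrak n$. Let $D(T)$ be the least $D\ge1$ such that polynomials of degree at most $D$ span $\mathcal O/\mathfrak n^T$. Then $D(T)/T\to0$.*

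*Proof:* Fix an integer $c\ge1$. Let $\mathfrak a_j$ be the ideal sheaf on $\mathbb P^M$ which is trivial away from the $y_i$ and has completion $I_{V_i}+\mathfrak m_{y_i}^j$ at $y_i$. For an irreducible curve $C$, let $\ell_j(C)$ be the degree of the divisor cut out by $\mathfrak a_j$ on its normalization. A branch through $y_i$ contributes $\min(\mathrm{ord}\,I_{V_i},\,j\,\mathrm{ord}\,\mathfrak m_{y_i})$. Hence $\ell_j(C)/j$ is non-increasing in $j$. We claim that for all large $j$,
$$c\,\ell_j(C)\le j\deg C\quad\text{for every }C.\tag{2}$$

We prove this for the curves contained in an irreducible subvariety $Y$, by induction on $m=\dim Y$. Let $m\ge1$. No formal branch of $Y$ lies in $V_i$. Otherwise a curve through the corresponding point of the normalization of $Y$ would contradict the hypothesis. So $O_Y/\mathfrak a_jO_Y$ has length $O(j^{m-1})$.

For large $D$ there is therefore a form $f$ of degree $D$ whose restriction to $Y$ is non-zero and lies in $\mathfrak a_{cD}O_Y$. If $C\subset Y$ and $f|_C\ne0$, then $\ell_{cD}(C)\le D\deg C$. This gives (2) for $j\ge cD$. The other curves lie in $Y\cap\{f=0\}$, where induction applies. The claim follows.

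Fix $j$ satisfying (2) and blow up $\mathfrak a_j$. Let $E$ be the exceptional divisor and $H$ the pull-back of a hyperplane. By (2) and the relative ampleness of $-E$, the divisor $jH-cE$ is nef. Choose $a\ge1$ with $aH-E$ ample. Then $a(j+1)H-(ac+1)E$ is ample.

For large $b$, the sections of its $b$-th multiple give forms $f_1,\dots,f_l$ of degree $D_0=ab(j+1)$ in $\mathfrak a_j^{b(ac+1)}$, with no common zero other than the $y_i$. Their images in $\mathcal O$ vanish to order at least $jabc\ge cD_0/2$ and generate an ideal of finite colength.

So $\mathcal O$ is a finite module over $\overline{\mathbb Q}[[f_1,\dots,f_l]]$, generated by polynomials of degree at most some $D_1$. Monomials in the $f_i$ of degree at least $2T/(cD_0)$ vanish modulo $\mathfrak n^T$. Hence $D(T)\le2T/c+D_1+1$. As $c$ is arbitrary, the lemma follows. $\square$

## 3. Germs along a Hecke orbit

In this section we assume the hypotheses of Theorem 1.5. Subsection 3.1 constructs the germs and Subsection 3.2 measures them. Proposition 3.3 is the key estimate.

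We enlarge $N$ so that 2.2 applies to both $S$ and $S'$, and so that $z$ is integral at all $p\nmid N$, for the lattices $\mathrm{Lie}(\mathcal G)$ and $\mathrm{Lie}(\mathcal G')$. We also arrange that $x$ and $x'$ extend over $O_F[1/N]$, and that there are étale coordinates $t_1,\dots,t_d$ on $\mathcal S$ along the section $x$ which vanish on it. Fix an embedding $\mathcal S\times\mathcal S'\subset\mathbb P^M$.

**3.1. The germs.** Let
$$\psi=\mathrm{per}_{x'}^{-1}\circ z\circ\mathrm{per}_x:\ \mathrm{Spf}\,F[[t]]=\widehat S_x\to\widehat S'_{x'}.$$
Choose lifts $\tilde x,\tilde x'$ to infinite level. They turn $z_\iota$ into an isomorphism $G_{\mathbb Q_p}\to G'_{\mathbb Q_p}$. For $p\nmid N$ it extends to $\mathcal G_{\mathbb Z_p}\to\mathcal G'_{\mathbb Z_p}$. Indeed, over every unramified extension, the integral points of these groups are the stabilizers of the Lie lattices.

**3.1.1. Lemma.** *Let $p\nmid N$, fix $\iota$, and put $R=W(\overline{\mathbb F}_p)[[t]]$. Then $\psi$ comes from a morphism $\mathrm{Spec}\,R\to\mathcal S'$. Over $\mathrm{Spec}\,R[1/p]$ there is an isomorphism $\mathbb L_p\simeq\psi^*\mathbb L'_p$ which is equivariant for $z_\iota$ and takes $\tilde x$ to $\tilde x'$.*

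*Proof:* The ring $R$ is the completed local ring of $\mathcal S_{W(\overline{\mathbb F}_p)}$ at the reduction of $x$. Identify $\mathcal G_{\mathbb Z_p}$ with $\mathcal G'_{\mathbb Z_p}$ by $z_\iota$. Apply Lemma 2.2.1 to $\mathcal S'$, to $y=x'$, and to the aperture of $\mathcal S$ on $\mathrm{Spf}\,R$. By Lemma 2.1.1 and $D_{dR}(z_\iota)=z$, the resulting morphism has Taylor series $\psi$. $\square$

Call a prime $q\nmid N$ *admissible* if it splits completely in $F$ and $z$ is Tate at $q$. Then $\mathcal G_{\mathbb Z_q}$ is split. Let $\lambda$ be the cocharacter which pairs to $1$ with every simple root, and put
$$Z_q=K_q\lambda(q)K_q/K_q.$$
This set does not depend on the choice of a Borel pair. Let $c_G$ be the order of the Weyl group, and let $2\rho$ be the sum of the positive roots. We have
$$|Z_q|=q^{\langle2\rho,\lambda\rangle}\sum_wq^{-\ell(w)}\le c_G\,q^{\langle2\rho,\lambda\rangle}.\tag{3}$$

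Let $n$ be a product of distinct admissible primes. Put $Z_n=\prod_{q\mid n}Z_q$ and $s=|Z_n|$. The finite étale cover $S_\infty\times^KZ_n\to S$ has a second finite étale map to $S$, namely $(\tilde y,gK)\mapsto[\tilde yg]$. Each $\zeta\in Z_n$ determines a branch $T_\zeta$ of this correspondence at $x$. The $z_q$ carry $Z_n$ to the analogous set for $G'$, and so $\zeta$ also determines a branch $T'_\zeta$ at $x'$. Define
$$\gamma_\zeta=(T_\zeta,\ T'_\zeta\circ\psi):\ \mathrm{Spf}\,\overline{\mathbb Q}[[t]]\to S\times S'.$$
These immersions have three properties.

**(a)** $\mathrm{Gal}(\overline{\mathbb Q}/F)$ permutes them, because $\psi$ is defined over $F$ and the $z_q$ are equivariant.

**(b)** Their centers $\gamma_\zeta(0)$ are distinct. Indeed, $h$ has trivial stabilizer in $G(\mathbb Q)$, since $x$ is Hodge generic and $G$ is adjoint.

**(c)** If one of them contains a branch of an algebraic curve, then so does the graph of $\psi$.

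**3.2. Interpolation determinants.** For $T\ge2$ put
$$r=\#\{I\in\mathbb N^d:|I|<T\},\qquad e=\sum_{|I|<T}I_1=\frac{r(T-1)}{d+1}.$$
Represent $\gamma_\zeta$ by a vector $X^\zeta$ of $M+1$ power series, not all vanishing at $0$. For monomials $f_1,\dots,f_{sr}$ of degree $D\ge1$ in $M+1$ variables, let
$$\Delta=\det\big(\text{coefficient of }t^I\text{ in }f_i(X^\zeta)\big)_{(\zeta,I),\,i},$$
where $\zeta\in Z_n$ and $|I|<T$. If each $X^\zeta$ is multiplied by a unit $b_\zeta(t)$, then
$$\Delta\text{ is multiplied by }\prod_\zeta b_\zeta(0)^{Dr}.\tag{4}$$

We say that the family $(\gamma_\zeta)$ has *size at most $c$* at a place $v$ if
$$\log|\Delta|_v\le c\,se+O\big(r(D+\log T)\big),$$
with an implied constant independent of $T$, $D$, and the monomials. By (4), this does not depend on the choice of the $X^\zeta$ over $\mathbb C_v$. Cauchy's inequalities give:

**(∗)** *If the $X^\zeta$ can be chosen analytic and bounded on the polydisc $|t_i|<\varepsilon$, then the size is at most $d\log(1/\varepsilon)$.*

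**3.3. Proposition.** *Let $v$ be a place above a prime $p\nmid N$.*

**(a)** *If $p\nmid n$, then the size at $v$ is at most $0$.*

**(b)** *If $p\mid n$, then the size at $v$ is at most $-\dfrac{\log p}{c_G\,p}$.*

*Proof:* Let $R$ be as in Lemma 3.1.1. Pull back the two Hecke covers to $\mathrm{Spec}\,R[1/p]$, the second one by $\psi$. Their factors at primes $q\ne p$ are split, by 2.2 (c). If $p\mid n$, their factors at $p$ are identified by Lemma 3.1.1, and at $t=0$ this identification is $z_p$. We obtain one finite étale cover $Y\to\mathrm{Spec}\,R[1/p]$ of degree $s$ and a morphism
$$\gamma:Y\to S\times S'$$
whose germs above $t=0$ are the $\gamma_\zeta$.

If $p\nmid n$, then $Y$ is split. The $X^\zeta$ can then be chosen with entries in $R[1/p]$, and (a) follows from (∗). We prove (b) in four steps.

**Step 1: passage to the generic point.** The divided derivatives $\partial^I/I!$ in the variables $t$ act on $O(Y)$. Locally on $\mathrm{Spec}\,R[1/p]$, choose a generator $b$ of $\gamma^*O(1)$. Form the determinant $\Delta_b$ of the functions $\partial^I(f_i/b^D)/I!$ on the $s$ sheets of $Y$. Its square is a function on the base. By (4), the section $\Delta_b^2\,\mathrm{Nm}(b)^{2Dr}$ does not depend on $b$.

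The line bundle $\mathrm{Nm}(\gamma^*O(1))$ is trivial. Fix a generator. The section above then becomes an element $\varphi\in R[1/p]$, and
$$|\varphi(0)|\le\|\varphi\|,$$
where $\|\cdot\|$ is the Gauss norm.

Let $\kappa$ be an algebraic closure of $\mathrm{Frac}(R/p)$. Let $\xi:R\to W=W(\kappa)$ be the homomorphism given by the Frobenius lift $t_i\mapsto t_i^p$. Then $\|\varphi\|=|\xi(\varphi)|$. Let $\Delta_\xi$ be the determinant formed with the germs of $\gamma$ above $\xi$, using any fixed choice of homogeneous coordinates. By (4),
$$\log|\Delta|_v\le\log|\Delta_\xi|+O(rD).\tag{5}$$

Taylor expansion at $\xi$ is a homomorphism $R\to A=W[[u]]$ with $t\mapsto\xi(t)+u$. It identifies $A$ with the completed local ring of $\mathcal S_W$ at a $\kappa$-point. This point lies above a generic point of the special fibre, so it is $\mu$-ordinary by 2.2 (d). By Proposition 2.3 we write $\mathrm{Spf}\,A=\mathbb T_{\mathfrak u}$.

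**Step 2: the components of the cover.** Let $O$ be obtained from $W$ by adjoining a root of unity of sufficiently large $p$-power order. Over $A_O=A\otimes_WO$, the monodromy acts on $Z_p$ through $\mathfrak u$. So the pull-back of $Y$ is the generic fibre of a disjoint union of isogenies
$$\mathbb T_{\mathfrak u_\zeta,O}\to\mathbb T_{\mathfrak u,O}.$$
Here $\zeta$ runs through representatives of the $\mathfrak u$-orbits in $Z_n$, and $\mathfrak u_\zeta$ is the stabilizer of $\zeta$.

Let $\mathcal M$ be the centralizer of $\mu$. Choose a Borel pair for which $\mu$ is dominant, and let $\mathcal N\supset U$ be its unipotent radical. Since $U\ne1$, some simple root $\alpha$ occurs in $U$. Put $\lambda'=s_\alpha\lambda$. Then $\langle\alpha,\lambda'\rangle=-1$, and $\langle\beta,\lambda'\rangle>0$ for all other positive roots $\beta$.

Call $\zeta\in Z_n$ *special* if its $p$-component lies in $\mathcal N(\mathbb Z_p)\lambda'(p)K_p/K_p$. This orbit has
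$$\prod_{\beta>0,\ \beta\ne\alpha}p^{\langle\beta,\lambda'\rangle}=p^{\langle2\rho,\lambda\rangle-1}$$
elements. By (3), the number $s_0$ of special elements satisfies
$$s_0\ge s/(c_G\,p).\tag{6}$$

Each special $\mathfrak u$-orbit has a representative $\zeta$ with $p$-component $mK_p$, where $m=m_0\lambda'(p)$ and $m_0\in\mathcal M(\mathbb Z_p)$. Let $(v_\beta)$ be the $m_0$-conjugate of a basis of root vectors of $\mathfrak u$. Then
$$m\mathfrak um^{-1}=p^{-1}\mathbb Z_pv_\alpha\oplus\Lambda,\qquad\mathfrak u_\zeta=\mathfrak u\cap m\mathfrak um^{-1}=\mathbb Z_pv_\alpha\oplus\Lambda,\tag{7}$$
where $\Lambda=\bigoplus_{\beta\ne\alpha}p^{\langle\beta,\lambda'\rangle}\mathbb Z_pv_\beta$.

**Step 3: factorization on a special component.** Let $\zeta$ and $m$ be as in (7). Since $\mu$ commutes with $m$, this component is already defined over $W$. Let
$$\pi:\mathbb T_{\mathfrak u_\zeta}\to\mathbb T_{\mathfrak u}$$
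be the isogeny induced by $\mathrm{Ad}(m^{-1}):\mathfrak u_\zeta\to\mathfrak u$. We show that $\gamma$ factors through $\pi$ on this component.

Let $\phi$ be the projection of $\gamma$ to $S$. Hecke translation by $m$ conjugates the $p$-adic monodromy by $m^{-1}$, and translation away from $p$ does not change it. By the functoriality of the Kummer torsor, $\phi^*\mathbb L_p$ is the pull-back by $\pi$ of the torsor of Proposition 2.3.

Apply Lemma 2.2.1 to the aperture on $\mathbb T_{\mathfrak u}$ and to $y=\phi(1)$. We get a morphism $j$ such that $\phi$ and $j\circ\pi$ agree at $1$. Their pull-backs of $\mathbb L_p$ are isomorphic by a map which is the identity at $1$. By Lemma 2.1.1, the two morphisms agree on the formal neighborhood of $1$. Their source is integral and $S$ is separated, so they are equal. The same argument applies to $S'$, since $\psi^*\mathbb L'_p\simeq\mathbb L_p$.

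**Step 4: the determinant.** Let $\mathcal A=\prod_\zeta O(\mathbb T_{\mathfrak u_\zeta,O})$, with $\zeta$ running through the orbit representatives. It is free of rank $s$ over $A_O$. If $(b_k)$ is a basis, then $(u^Ib_k)$ is an $O$-basis of $\mathcal A/(u)^T$. The matrix of Taylor coefficients of this basis, at the $s$ points above $u=0$, is block triangular. Its diagonal blocks consist of values of the $b_k$, which are integral. So its determinant has absolute value at most $1$.

Choose homogeneous coordinates for $\gamma$ in $\mathcal A$. On a special component, Step 3 lets us choose them in the subring $\pi^*O(\mathbb T_{\mathfrak u,O})$. Let $\tau$ be the multiplicative coordinate corresponding to $v_\alpha$, and let $a$ be its value at $u=0$. By (7), the ring of the component and this subring are
$$O[[\tau-a]]\,\widehat\otimes\,O(\mathbb T_{\Lambda,O})\qquad\text{and}\qquad O[[\tau^p-a^p]]\,\widehat\otimes\,O(\mathbb T_{\Lambda,O}).$$

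The ideal $(u)$ is generated by $\tau-a$ and by $d-1$ coordinates $u'$ on the other factors of $\mathbb T_{\mathfrak u}$. Let $(b'_k)$ be a basis of $O(\mathbb T_{\Lambda,O})$ over $O[[u']]$. Modulo $(u)^T$, the subring is spanned by the elements $(\tau^p-a^p)^i\,u'^{I'}b'_k$ with $i+|I'|<T$. We have
$$\tau^p-a^p\equiv pa^{p-1}(\tau-a)\pmod{(\tau-a)^2}.$$
So these elements form a triangular matrix with respect to the basis $(\tau-a)^iu'^{I'}b'_k$. Its determinant is a unit times $p^{e\delta}$, where $\delta$ is the degree of the component.

The degrees of the special components add up to $s_0$. Hence all $f_i(X)$ lie in a sublattice of $\mathcal A/(u)^T$ of determinant $p^{es_0}$, and $|\Delta_\xi|\le p^{-es_0}$. Together with (5) and (6), this proves (b). $\square$

## 4. The proof of the Main Theorem B

**4.1. Proposition.** *Under the hypotheses of Theorem 1.5, the graph of $\psi$ contains a branch of an algebraic curve through $(x,x')$.*

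*Proof:* We first choose the primes. For admissible $q$, the order of $\mathcal G(\mathbb Z/q^k)$ is a power of $q$ times $\prod_i(q^{d_i}-1)$, where the $d_i$ are the degrees of the Weyl group. The primes $q$ for which this product is divisible by $p^{a+1}$ for some $p\mid N$ have density tending to $0$ as $a\to\infty$. By 1.5 (ii), we can fix $a$ and a set $\mathcal P$ of admissible primes for which no such divisibility holds, with
$$\sum_{q\in\mathcal P}\frac{\log q}{q}=\infty.$$
Let $n$ be a product of distinct primes of $\mathcal P$.

Let $v$ be archimedean or divide $N$. We bound the size at $v$ independently of $n$. Choose a polydisc about $x$ on which $t$ is a system of coordinates and $\psi$ converges. If $v$ is archimedean, both Hecke covers split on it. If $v\mid N$, Lemma 2.4 gives one smaller polydisc on which they split for every $q\in\mathcal P$, and hence for every $n$. After a fixed further shrinking, the $\gamma_\zeta$ have bounded analytic homogeneous coordinates. By (∗), the size at $v$ is at most a constant $c_v$ independent of $n$.

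Assume that the proposition is false. Choose a linear form $\ell$ with integer coefficients which vanishes at no $\gamma_\zeta(0)$, and normalize $\ell(X^\zeta)=1$. By 3.1 (b), 3.1 (c), and Lemma 2.5, for each $T$ there are monomials of degree $D=o(T)$ with $\Delta\ne0$. By 3.1 (a), we have $\Delta^2\in F^\times$.

Outside a finite set of places which does not depend on $T$, the Hecke correspondences extend to finite étale correspondences of the models, and $\ell$ does not vanish at the reductions of the $\gamma_\zeta(0)$. At these places Lemma 3.1.1 shows that the $X^\zeta$ are integral, and so $|\Delta|_v\le1$.

At the remaining places we use the bounds $c_v$ and Proposition 3.3. Divide the product formula by $se$ and let $T\to\infty$. Since $r(D+\log T)/e\to0$, we get
$$0\le\sum_{v\mid N\infty}\frac{[F_v:\mathbb Q_v]}{[F:\mathbb Q]}\,c_v-\frac1{c_G}\sum_{q\mid n}\frac{\log q}{q}.$$
This fails for suitable $n$. $\square$

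**4.2. Hodge isomorphisms are Tate.** An isomorphism $\alpha:\mathfrak g_{x,B}\to\mathfrak g'_{x',B}$ of Lie algebras and of Hodge structures is the same as an isomorphism of Shimura pairs which takes $h$ to $h'$. Then $x'$ is obtained from $x$ by an isomorphism of Shimura varieties and a Hecke correspondence. By the functoriality recalled in 1.1, $\alpha$ induces an isomorphism of de Rham realizations over a finite extension of $F$. Its $\iota$-component is $\alpha\otimes\mathbb Q_p$ for every $\iota$. In particular, it is Tate at almost all primes.

**4.3. Reduction to simple groups.** Fix a prime $p$ at which $z$ is Tate. The algebras $\mathcal C=\mathrm{End}_G(\mathfrak g)$ and $\mathcal C'=\mathrm{End}_{G'}(\mathfrak g')$ are products of number fields, one for each $\mathbb Q$-simple factor. They act on all realizations.

Conjugation by $z$ is an isomorphism $\mathcal C\otimes F\to\mathcal C'\otimes F$. Under every $\iota$, its matrix in rational bases becomes the matrix of conjugation by $z_p$. Thus each entry is equal to all its conjugates, and is rational. So $z$ matches the $\mathbb Q$-simple factors of $G$ with those of $G'$. By projecting to the Shimura varieties of these factors, we can assume that $G$ and $G'$ are $\mathbb Q$-simple.

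**4.4. The monodromy of the curve.** Let $C$ be the normalization of the curve of Proposition 4.1, with the base point given by the branch. We view $z_{\mathbb C}$ as an isomorphism $G_{\mathbb C}\to G'_{\mathbb C}$. It induces an isomorphism of the compact duals $\check{\mathcal X}\to\check{\mathcal X}'$, whose graph we denote by $\Gamma$. By analytic continuation, the period map of the universal cover of $C(\mathbb C)$ has its image in $\Gamma$.

Let $H\subset G\times G'$ be the identity component of the Zariski closure of the monodromy group of $C$. It is defined over $\mathbb Q$. It preserves the Zariski closure of the image of the period map. Hence
$$H(\mathbb C)\cdot(h,h')\subset\Gamma.$$

The projection of $C$ to $S$ passes through the Hodge generic point $x$. So the image of $H$ in $G$ is normal, by the theorem of Deligne and André [An, Thm. 1]. This image is non-trivial, because $C\to S$ is not constant and an algebraic curve has no non-constant bounded holomorphic function. Thus $H$ surjects onto $G$, and the orbit above is all of $\Gamma$.

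Let $G'_0$ be the product of the simple factors of $G'_{\mathbb C}$ which act trivially on $\check{\mathcal X}'$. As $H$ preserves $\Gamma$, every $(g,g')\in H(\mathbb C)$ satisfies
$$g'\equiv z(g)\pmod{G'_0}.\tag{8}$$
Since $G'$ is $\mathbb Q$-simple, $G'_0$ contains no non-trivial subgroup defined over $\mathbb Q$. Hence $H\to G$ is injective, and $H$ is the graph of a homomorphism $\alpha:G\to G'$ over $\mathbb Q$. By (8), $\alpha$ is non-trivial. It is therefore an isomorphism.

The subalgebra $\mathrm{Fil}^0_{h'}$ contains $\mathrm{Lie}(G'_0)$. So (8) gives
$$\alpha^{-1}(\mathrm{Fil}^0_{h'})=z^{-1}(\mathrm{Fil}^0_{h'})=\mathrm{Fil}^0_h.$$
Since $\mathrm{Fil}^1$ is the nilpotent radical of $\mathrm{Fil}^0$, the map $\alpha$ is an isomorphism of Hodge structures.

**4.5. End of the proof.** It remains to show that $z=\alpha$. Enlarge $F$ as in 4.2 and put $\beta=\alpha^{-1}z$. Its $\iota$-component is an automorphism $\beta_p$ of $\mathfrak g_{x,p}$ which does not depend on $\iota$.

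By (8), $\beta$ is the identity on some simple factor of $\mathfrak g_{x,dR}\otimes_F\overline{\mathbb Q}$. This factor corresponds to an embedding $\sigma:\mathcal C\to\overline{\mathbb Q}$. By (1), $\beta_p$ is the identity on the factor of $\mathfrak g_{x,p}\otimes\overline{\mathbb Q}_p$ corresponding to $\iota\circ\sigma$. As $\iota$ varies, $\iota\circ\sigma$ runs through all embeddings of the field $\mathcal C$. Hence $\beta_p=1$, and so $\beta=1$. Thus $z$ is Hodge. $\square$

## 5. The proof of the Main Theorem A

If $z$ is Hodge, then it is Tate at almost all primes by 4.2. For the converse, enlarge $F$ so that it splits $G$. The primes which split completely in $F$ have positive density, so Theorem 1.5 applies. This proves Theorem 1.3.

For Corollary 1.4, write $x=[h,g]$ and $x'=[h',g']$. As $G$ is adjoint, an inner Hodge isomorphism is an element of $G(\mathbb Q)$ which conjugates $h$ to $h'$. The corollary now follows from Theorem 1.3 and 4.2. $\square$
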